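\documentclass[a4paper]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmsub}[equation]{Theorem}
\newtheorem{propsub}[equation]{Proposition}
\newtheorem{lemsub}[equation]{Lemma}
\newtheorem{corsub}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defnsub}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmksub}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
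\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[The $p$-rank in families with big monodromy]{On the $p$-rank in families of abelian varieties with big monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The purity theorem bounds the codimension of the $p$-rank strata in a family of abelian varieties, provided that they are non-empty. We prove that they are non-empty whenever the dimension allows it, for every generically ordinary family with big monodromy. Namely, the closure of a $d$-dimensional such subvariety of the Siegel modular variety of genus $g$ contains a point of $p$-rank at most $\max(g-d,0)$. In particular, if $d\geq g$ then the subvariety contains an abelian variety of $p$-rank zero. The bound is optimal. It holds for every prime $p$, and the subvariety need not lift to characteristic zero.
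\end{abstract}
\keywords{Abelian varieties, Newton strata, $p$-rank, Hasse invariant, monodromy}
\subjclass[2020]{14K10, 14G17, 14L05, 14G35}
\maketitle
\tableofcontents

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic $p>0$. Write $\cA_g$ for a connected Siegel modular variety over $k$, of genus $g$ and neat level prime to $p$, and $\cA_g^*$ for its minimal compactification. The Newton strata of $\cA_g$ are well understood. Oort \cite{Oort04} showed that each of them is almost the product of a central leaf and an isogeny leaf. Hamacher \cite{Ham} and Kim \cite{Kim} established the same structure in the formal neighbourhoods of Hodge-type Shimura varieties, at hyperspecial and parahoric level respectively.

Now let $X\subset\cA_g$ be an arbitrary irreducible subvariety of dimension $d$. The purity theorems of Oort \cite{Oort74} and de Jong--Oort \cite{dJO} show that if $X$ meets a closed stratum of codimension $j$, then the intersection has codimension at most $j$ in $X$. These are local results, and they leave open the global question: \emph{which strata does the closure of $X$ meet?}

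For Shimura varieties one answers this question using special points \cite{KMS}. For the $p$-rank strata in the moduli spaces of curves and of hyperelliptic curves, one uses explicit singular curves \cite{FvdG,GP}. Methods from characteristic zero apply when $p$ is large; see \cite{UY} for special loci in the moduli space of curves. None of this is available for a general $X$. The ampleness of the Hodge line bundle shows that the closure of $X$ contains a non-ordinary point if $d\geq1$. More generally, van der Geer's description of the tautological ring \cite{vdG} implies that it contains a point of $p$-rank $g-r$ for some $r$ with $r(r+1)/2\geq d$. This drop of about $\sqrt{2d}$ is all that one can say without a hypothesis, as the product of $\cA_r$ with a fixed ordinary abelian variety shows.

The goal of this paper is to show that, for families with big monodromy, the $p$-rank drops as far as the dimension count predicts. If $X$ is generically ordinary, then the absolute Galois group of $k(X)$ acts on the \'etale $p$-adic Tate module of the generic fibre. We say that $X$ has \emph{big monodromy} if the Zariski closure of its image contains $\SL_g$. For $k=\Fpbar$, this holds as soon as the $\ell$-adic monodromy group is Zariski dense in $\Sp_{2g}$ for one prime $\ell\neq p$; \emph{cf.} Remark~\ref{rmk:ladic}. The $p$-rank of a boundary point of $\cA_g^*$ is its torus rank plus the $p$-rank of its abelian part.

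\begin{thm}\label{thm:main}
Let $X\subset\cA_g$ be an irreducible closed subvariety of dimension $d$ which is generically ordinary and has big monodromy. Let $X^*$ be its closure in $\cA_g^*$.
\begin{enumerate}
\item (Corollary~\ref{cor:strata}) For $0\leq j\leq\min(d,g)$, the locus of points of $X^*$ of $p$-rank at most $g-j$ is non-empty, of dimension at least $d-j$.
\item In particular, if $d\geq g$ then $X$ contains an abelian variety of $p$-rank zero.
\end{enumerate}
\end{thm}

The theorem is optimal for all $d$ and $g$ (Remark~\ref{rmk:sharp}), and it applies equally to families of curves (Corollary~\ref{cor:curves}). The closed Newton strata of codimension at most $3$ are $p$-rank strata. So for $d\leq3$ the theorem says that $X^*$ meets every closed Newton stratum of codimension at most $d$. It is natural to expect the same for all $d$, but we do not prove this. Nor do we treat families whose generic fibre is not ordinary.

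Let us describe the proof. We study how the Hasse invariant varies in the $p$-power isogeny class of the generic fibre $A$. If $V$ is the rational \'etale Tate module of $A$, then the members of this class correspond to pairs of lattices $(T_1,T_2)$ in $V$. Each pair gives a nef divisor $H(T_1,T_2)$ on an alteration of $X^*$, the zero divisor of its Hasse invariant. The main local ingredient is the following lower bound.

\begin{prop}[Proposition~\ref{prop:local}]\label{prop:intro}
Let $\cG$ be a principally polarised $p$-divisible group over $k[[s]]$ with connected special fibre and ordinary generic fibre. Assume that the extension parameters of its generic fibre are linearly independent. Let $\varphi,\psi$ be non-zero linear forms on its rational \'etale Tate module. Then the valuation of the Hasse invariant is bounded away from zero on the pairs $(T_1,T_2)$ with $\varphi(T_1)\subset\Zp$ and $\psi(T_2)\subset\Zp$.
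\end{prop}

Suppose that the minimal $p$-rank on $X^*$ is $f\geq1$. By enlarging $T_1$ along a hyperplane of $V$ we obtain a decreasing sequence of nef divisors $N_m$. A Chern class computation shows that $N_m^d\to0$ if $d>g-f$. In that case the $N_m$ behave numerically like the pull-back of an ample divisor along a fibration with positive-dimensional fibres. Proposition~\ref{prop:intro} shows that the locus of $p$-rank $f$ contains such numerical fibres. In the Igusa tower this locus falls into many pieces, according to which multiplicative subgroup of $A$ stays multiplicative. By the Hodge index theorem, the fibres in different pieces are proportional. It follows that they have degree zero against the Hasse divisor of $A$, which is absurd.

Several ingredients have well-known antecedents. Following heights along the quotients by a $p$-divisible subgroup goes back to Tate, Zarhin and Faltings. The proof of Proposition~\ref{prop:intro} rests on a linear disjointness theorem of de Jong \cite{dJ98}. We apply it to an overconvergent hull, in the manner of Tsuzuki \cite{Tsu} and D'Addezio \cite{DA23}. The relation between extension parameters and monodromy is due to Chai \cite{Chai}. The use of the Hodge index theorem on disjoint divisors is modelled on \cite{Tot,BPS}.

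In \S\ref{sec:prelim} we introduce the divisors $H(T_1,T_2)$ and prove their basic properties. In \S\ref{sec:local} we prove Proposition~\ref{prop:intro}. In \S\ref{sec:global} we deduce Theorem~\ref{thm:main}.

\section{Notation and preliminaries}\label{sec:prelim}
The \emph{$p$-rank} of a semi-abelian variety $G$ over an algebraically closed field is $\dim_{\Fp}\Hom(\mu_p,G)$. We write $G[F^n]$ for the kernel of the $n$th relative Frobenius, and $\omega_G$ for the sheaf of invariant differentials of a group scheme $G$.

\subsection{The setting}\label{subsec:setting}
From now on, $X$ is a normal projective variety over $k$ of dimension $d\geq1$, and $A\to X$ is a semi-abelian scheme of relative dimension $g$. We assume that its generic fibre is an ordinary principally polarised abelian variety. Fix an algebraic closure $\Omega$ of $k(X)$, and set
\[
T:=\varprojlim A[p^n](\Omega),\qquad V:=T\otimes\Qp .
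\]
Through the Weil pairing, $T$ is also the character group of the connected part of $A_\Omega[p^\infty]$.

\begin{defnsub}
We say that $A$ has \emph{big monodromy} if the Zariski closure of the image of $\Aut(\Omega/k(X))$ in $\GL(V)$ contains $\SL(V)$.
\end{defnsub}
In this case every open subgroup of $\Aut(\Omega/k(X))$ acts irreducibly on $V$, $V^\vee$ and $\Sym^2V$.

\begin{rmksub}\label{rmk:ladic}
Let $k=\Fpbar$, and assume that the $\ell$-adic monodromy group is Zariski dense in $\Sp_{2g}$. By \cite{DA20}, the overconvergent isocrystal of $A$ also has monodromy group $\Sp_{2g}$. By \cite[Theorem~1.1.1]{DA23}, the monodromy group of the convergent isocrystal on the ordinary locus is then the Siegel parabolic subgroup. Its action on the unit-root part computes the Zariski closure of the monodromy on $V^\vee$ \cite{Crew}. Hence $A$ has big monodromy.
\end{rmksub}

\begin{rmksub}\label{rmk:Bertini}
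A \emph{generic linear section} of a variety in projective space is its intersection with the geometric generic linear subspace of a given codimension. It is defined over an algebraically closed extension of $k$. A generic linear section of positive dimension has the same monodromy group as the variety. This follows by applying Bertini's irreducibility theorem \cite[\S6]{Jou} to connected finite \'etale covers of a smooth dense open subset.
\end{rmksub}

\subsection{Review of intersection theory on alterations}
A \emph{model} is a normal projective variety over $X$ whose function field is a finite extension of $k(X)$ in $\Omega$. A \emph{divisor} is a $\Q$-Cartier divisor on some model, identified with its pull-backs. We write $D\leq D'$ if $D'-D$ is effective. Intersection numbers are computed on a model and divided by its degree over $X$. A valuation of $\Omega/k$ has a centre on each model, and every point of a model is such a centre.

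We will use the following standard facts.
\begin{enumerate}
\item[(I1)] The product of an effective divisor and $d-1$ nef divisors is non-negative. Hence products of nef divisors are monotone for $\leq$.
\item[(I2)] Finitely many divisors have a minimum and a maximum, and the maximum of nef divisors is nef.
\item[(I3)] (Hodge index theorem.) If $D_1,\dots,D_{d-2}$ are nef, then the form $(D,D')\mapsto DD'D_1\cdots D_{d-2}$ has at most one positive eigenvalue.
\end{enumerate}
For (I2), blow up until the divisors are locally totally ordered. Near the generic point of a given curve the maximum then equals one of them, so its degree on the curve is at least the degree of that one.

\subsection{Hasse divisors in an isogeny class}
Let $T_1,T_2\subset V$ be lattices. As $\Omega$ is perfect, there is an abelian variety $B=B(T_1,T_2)$ over $\Omega$, with a $p$-power quasi-isogeny to $A_\Omega$, such that $B[p^\infty]$ has \'etale Tate module $T_1$ and its connected part has character group $T_2$. The Verschiebung and the Frobenius identify $B(pT_1,T_2)$ and $B(T_1,pT_2)$ with $B^{(p)}$.

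By Gabber's lemma \cite[1.6]{Del}, $B$ extends to a semi-abelian scheme over some model. Isogenies extend too \cite[I.2.7]{FC}, and the extensions are flat and quasi-finite. Some power of $\det\omega_B$ is globally generated \cite[V.2.1]{FC}.

\begin{defnsub}
Let $H(T_1,T_2)$ be the divisor of the Hasse invariant of $B(T_1,T_2)$, that is, of the determinant of the Verschiebung $\omega_B\to\omega_B^{(p)}$. We set $H:=H(T,T)$.
\end{defnsub}
Thus $H(T_1,T_2)$ is effective and nef, and
\begin{equation}\label{eqn:Frob}
H(pT_1,T_2)=H(T_1,pT_2)=pH(T_1,T_2).
\end{equation}
The divisor $H$ is big if the moduli map of $A$ is generically finite.

Let $\nu$ be a valuation of $\Omega/k$, and let $f(\nu)$ be the $p$-rank of $A$ at its centre. The Cartier dual of $A[F^n]$ is finite flat over $X$, and its group of $\Omega$-points is $T/p^nT$. Let $T_\nu\subset T$ consist of the elements which specialise to zero at $\nu$ for every $n$, and set $V_\nu:=T_\nu\otimes\Qp$. Then $T/T_\nu$ is the character group of the multiplicative part of the formal group at the centre. So it is free of rank $f(\nu)$. By functoriality, the same construction for $B(T_1,T_2)$ gives $T_2\cap V_\nu$.

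The next lemma is a local form of a known formula for heights; \emph{cf.} \cite{Yuan,GLP}.
\begin{lemsub}\label{lem:mult}
Let $T_2'\subset T_2$ be lattices. Then $H(T_1,T_2')-H(T_1,T_2)$ is effective. The centre of $\nu$ lies outside its support if and only if $T_2\cap V_\nu\subset T_2'$.
\end{lemsub}
\begin{proof}
By d\'evissage we may assume that $pT_2\subset T_2'$. Put $B=B(T_1,T_2)$ and $B'=B(T_1,T_2')$. The Frobenius factors as $B\to B'\to B^{(p)}$; let $G$ and $G'$ be the kernels of the two maps. We have exact sequences of finite flat group schemes of height one
\[
0\to G\to B[F]\to G'\to0,\qquad 0\to G'\to B'[F]\to G^{(p)}\to0 .
\]
The divisor $\delta(G)$ of the determinant of the Verschiebung on $\omega_G$ is additive in such sequences. Hence the difference in the statement is $(p-1)\delta(G)$. It vanishes exactly where $G$ is multiplicative, that is, where its Cartier dual is \'etale. The $\Omega$-points of this dual form the group $T_2/T_2'$, and those which specialise to zero form the image of $T_2\cap V_\nu$.
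\end{proof}

The following is a variant of the Chern class computations in \cite{vdG}.
\begin{lemsub}\label{lem:Chern}
Let $T_1=T^0\supset T^1\supset\dots\supset T^g=pT_1$ be lattices with successive indices $p$, and set
\[
x_i:=(p-1)^{-2}\big(H(T^i,T_2)-H(T^{i-1},T_2)\big).
\]
Then $x_i\geq0$. If all fibres of $A$ have $p$-rank at least $f$, and $d>g-f$, then
\[
\sum_{1\leq i_1\leq\dots\leq i_d\leq g}x_{i_1}\cdots x_{i_d}=0 .
\]
\end{lemsub}
\begin{proof}
We work on a sufficiently large smooth model \cite{dJ96}, in Chow groups with rational coefficients. Put $B_i=B(T^i,T_2)$. The isogeny $B_i\to B_{i-1}$ is generically \'etale. If $G$ is its kernel, we get an exact sequence
\[
0\to\omega_{B_{i-1}}\to\omega_{B_i}\to\omega_G\to0 .
\]
Let $\Delta$ be the divisor of the determinant of the first map. This map commutes with the Verschiebung, so $H(T^i,T_2)-H(T^{i-1},T_2)=(p-1)\Delta$. Thus $\Delta=(p-1)x_i$, and $x_i\geq0$.

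The group scheme $G$ is separated, quasi-finite and flat, with fibres of order $p$ or $1$. It is finite over the open set where the order is $p$, and this open set contains $\Delta$. There, by \cite{TO}, $\omega_G$ is the cokernel of a map $\cI^{\otimes p}\to\cI$, for a line bundle $\cI$. Hence $\omega_G$ is a line bundle on $\Delta$ whose $(p-1)$st power is $\cO(-\Delta)|_\Delta$. The Riemann--Roch theorem for the inclusion of $\Delta$ gives
\[
\ch(\omega_G)=e^{-x_i}(1-e^{-\Delta})=e^{-x_i}-e^{-px_i}.
\]
Sum over $i$ and use $\omega_{B_g}\cong\omega_{B_0}^{(p)}$. In degree $n\geq1$ we obtain $\ch_n(\omega_{B_0})=-\sum_i(-x_i)^n/n!$. Therefore
\[
c(\omega_{B_0})=\prod_{i=1}^g(1-x_i)^{-1},
\]
and the sum in the statement is $c_d(\omega_{B_0})$.

It remains to show that $\omega_{B_0}$ has a trivial subbundle of rank $f$. On a large model, each element of $T_2/pT_2$ defines a character $B_0[F]\to\mu_p$, because generic sections of the finite Cartier dual extend. Pulling back the standard invariant differential of $\mu_p$ gives a map $(T_2/pT_2)\otimes\cO\to\omega_{B_0}$. At a geometric point, compose it with the restriction to the multiplicative part of $B_0[F]$. The kernel of the composite is an $\Fp$-rational subspace of codimension at least $f$. There are finitely many such subspaces, so some $f$-dimensional subspace of $(T_2/pT_2)\otimes k$ meets them all trivially. It generates the required subbundle.
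\end{proof}

\section{A lower bound for Hasse invariants}\label{sec:local}

\subsection{Review of overconvergent Witt vectors}
Let $\kappa$ be an algebraically closed field of characteristic $p$. Let $K$ be an algebraic closure of $\kappa((s))$, with valuation $v$ and valuation ring $\cO$, and let $K^s\subset K$ be the separable closure. For $x=\sum p^i[x_i]\in W(K)$ we set
\[
v_i(x):=\min\{0,v(x_0),\dots,v(x_i)\}.
\]
For vectors and matrices we take the minimum over the entries. Writing $\sigma$ for the Frobenius, we have
\begin{gather*}
v_i(x+y)\geq\min\{v_i(x),v_i(y)\},\qquad v_i(xy)\geq v_i(x)+v_i(y),\\
v_i(\sigma x)=pv_i(x),\qquad v_{i+1}(px)=v_i(x).
\end{gather*}
If $a\in W(\cO)$ has non-zero image $\bar a\in\cO$, then the geometric series gives
\begin{equation}\label{eqn:inverse}
v_i(a^{-1})\geq-(i+1)v(\bar a).
\end{equation}

Let $R^\dagger\subset W(K)$ be the ring of those $x$ with $v_i(x)\geq-C(i+1)$ for some $C$ and all $i$. It is a $\sigma$-stable discrete valuation ring with uniformiser $p$. Set $L:=W(K)[1/p]$ and $L^\dagger:=R^\dagger[1/p]$. Let $\cE$ be the fraction field of the $p$-adic completion of $W(\kappa)((s))$, embedded in $L$ by $s\mapsto[s]$, and set $\cE^\dagger:=\cE\cap L^\dagger$.

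\begin{thmsub}[de Jong {\cite[Proposition~8.1]{dJ98}}]\label{thm:dJ}
The multiplication map $L^\dagger\otimes_{\cE^\dagger}\cE\to L$ is injective.
\end{thmsub}

\subsection{The local bound}
Let $\cG$ be a principally polarised $p$-divisible group of dimension $r\geq1$ over $\kappa[[s]]$, with connected special fibre and ordinary generic fibre. Let $V_0$ be the rational \'etale Tate module of $\cG_K$. Over $K^s$ we have
\[
\Ext^1(\Qp/\Zp,\mu_{p^\infty})=\varprojlim K^{s\times}/(K^{s\times})^{p^n}.
\]
So the connected-\'etale sequence of $\cG_{K^s}$ defines a linear map
\[
q:\Sym^2V_0\to\big(\varprojlim K^{s\times}/(K^{s\times})^{p^n}\big)\otimes\Q ,
\]
the symmetry coming from the polarisation. We say that the \emph{extension parameters are linearly independent} if $q$ is injective.

As before, two lattices $T_1,T_2\subset V_0$ define a $p$-divisible group $\cG(T_1,T_2)$ over $\cO$, isogenous to $\cG_\cO$. Let $h(T_1,T_2)$ be the valuation of its Hasse invariant. It satisfies the analogue of \eqref{eqn:Frob}.

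\begin{propsub}\label{prop:local}
Assume that $q$ is injective, and let $\varphi,\psi\in V_0^\vee$ be non-zero. Then there is $\varepsilon>0$ such that $h(T_1,T_2)\geq\varepsilon$ whenever $\varphi(T_1)\subset\Zp$ and $\psi(T_2)\subset\Zp$.
\end{propsub}

We assume that $q$ is injective for the rest of this subsection. Let $D$ be the contravariant Dieudonn\'e module of $\cG$ over $W(\kappa)[[s]]$, with its Frobenius $F$, connection $\nabla$ and symplectic form. A subscript denotes extension of scalars. We have the slope decomposition
\[
D_L=D^0\oplus D^1,\qquad D^0=V_0^\vee\otimes L,\qquad D^1=V_0\otimes L,
\]
on which $F$ acts as $\sigma\oplus p\sigma$. The subspace $D^0$ comes from a horizontal subspace of $D_\cE$. Torsion points of $\cG_K$ and of its dual extend over $\cO$. Hence:
\begin{equation}\label{eqn:integral}
\begin{gathered}
\text{the $D^0$-components of elements of $D_{W(\cO)}[1/p]$ lie in $V_0^\vee\otimes W(\cO)[1/p]$;}\\
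\text{the subspace $V_0\subset D^1$ is contained in $D_{W(\cO)}[1/p]$.}
\end{gathered}
\end{equation}
Let $\mathfrak{sp}(D_L)=\s_{-1}\oplus\s_0\oplus\s_1$ be the slope decomposition. Here $\s_{-1}\subset\Hom(D^1,D^0)$ and $\s_1\subset\Hom(D^0,D^1)$ are the subspaces of symmetric maps.

\begin{lemsub}\label{lem:lower}
If $M\subset\bigwedge^rD_\cE$ is a subspace stable under $F$ and $\nabla$, then $M_L$ is stable under $\s_{-1}$.
\end{lemsub}
\begin{proof}
We regard $M$ and $\bigwedge^rD_\cE$ as $F$-isocrystals over $K^s$. Let $\mathbf{1}(-i)$ be the constant $F$-isocrystal of rank one and slope $i$. The slope filtration of $\bigwedge^rD_\cE$ has graded pieces $Q_i\otimes\mathbf{1}(-i)$, where $Q_i=\bigwedge^{r-i}V_0^\vee\otimes\bigwedge^iV_0$. Those of $M$ are $M_i\otimes\mathbf{1}(-i)$, for $\Qp$-subspaces $M_i\subset Q_i$.

Let $(\xi_a)$ be a basis of the symmetric bilinear forms on $V_0$. It is also an $L$-basis of $\s_{-1}$. The extension class of $D_\cE$ is $\sum\xi_a\otimes q_a$, with $q_a\in\Ext^1(\mathbf{1}(-1),\mathbf{1})$. The $q_a$ are linearly independent over $\Qp$, because $q$ is injective and the Dieudonn\'e functor over $K^s$ is fully faithful \cite[4.1.1]{BM}.

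The extension between two consecutive graded pieces of $\bigwedge^rD_\cE$ has class $\sum\xi_a\otimes q_a$, where now $\xi_a:Q_{i+1}\to Q_i$ acts as a derivation. Since $M$ is a subobject, the induced class with coefficients in $\Hom(M_{i+1},Q_i/M_i)$ vanishes. Thus $\xi_aM_{i+1}\subset M_i$ for all $a$. Finally, $M_L=\bigoplus M_i\otimes L$.
\end{proof}

\begin{lemsub}\label{lem:unit}
An $F$-stable subspace $I\subset D^0$ which comes from a subspace of $D_{L^\dagger}$ is zero.
\end{lemsub}
\begin{proof}
Suppose that $I\neq0$. Then $I$ contains a vector $x\in D_{W(K)}$, not divisible by $p$, with $Fx=x$. As $F$ is bijective on $I\cap D_{W(K)}$, its matrix $\Phi$ in a basis of $I\cap D_{R^\dagger}$ is invertible over $R^\dagger$. The coordinate vector $c$ of $x$ satisfies $\sigma c=\Phi^{-1}c$. So $(p-1)v_i(c)\geq v_i(\Phi^{-1})$, and $x\in D_{R^\dagger}$.

Now write $x$ in a basis of $D$. Since the Verschiebung preserves $D_{W(\cO)}$, we have $p\,\sigma x=\Psi x$ for a matrix $\Psi$ over $W(\cO)$. Hence $pv_i(x)\geq v_{i+1}(x)$. If some $v_i(x)$ were negative, the sequence would decrease exponentially, contradicting $x\in D_{R^\dagger}$. So $x\in D_{W(\cO)}$.

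The special fibre of $\cG$ is connected. So for some $n\geq1$ the matrix of $F^n$ modulo $p$ has entries of positive valuation. The equation $F^nx=x$ then forces $x\equiv0 \bmod p$, a contradiction.
\end{proof}

Let $u\in\bigwedge^rD_\cE$ be a generator of $\bigwedge^rD^0$.
\begin{lemsub}\label{lem:generic}
Let $\lambda$ be a linear form on $\bigwedge^rD_{L^\dagger}$, extended to $L$. If $\lambda(u)=0$, then $\lambda(\s_1u)=0$.
\end{lemsub}
\begin{proof}
Write $u=\sum c_im_i$, with $m_i\in\bigwedge^rD_{\cE^\dagger}$ and with $c_i\in\cE$ linearly independent over $\cE^\dagger$. Let $M$ be the $\cE^\dagger$-span of the $m_i$. By Theorem~\ref{thm:dJ}, $\lambda$ kills $M$. So it suffices to prove that $M_L$ is stable under $\s_1$.

The annihilator of $M$ consists of the forms over $\cE^\dagger$ which kill $u$. As the line $\cE u$ is stable under $F$ and $\nabla$, so are this annihilator and $M$. Let $\g\subset\mathfrak{sp}(D_{\cE^\dagger})$ be the stabiliser of $M$. Then $\g_L$ is $F$-stable, hence graded by slopes. By Lemma~\ref{lem:lower} it contains $\s_{-1}$.

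We claim that $\g$ acts absolutely irreducibly. Extend scalars to an algebraic closure of $L$. If $x\notin D^0$ then $\s_{-1}x=D^0$. So a $\g$-stable subspace either lies in the Lagrangian $D^0$ or contains it. In particular, every isotropic stable subspace lies in $D^0$, and there is a largest one, $I$. By uniqueness $I$ is defined over $\cE^\dagger$ and is $F$-stable. Thus $I=0$ by Lemma~\ref{lem:unit}. A stable subspace containing $D^0$ has isotropic orthogonal complement, so it is the whole space. This proves the claim.

It follows that $\g$ is semisimple, so the trace form is non-degenerate on it. This form pairs slope $-1$ with slope $1$. Since $\dim\s_1=\dim\s_{-1}$, we conclude that $\s_1\subset\g_L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that the assertion is false. Scaling $T_2$ by powers of $p$, we find for each $j\geq0$ lattices with
\[
\varphi(T_1)\subset\Zp,\qquad\psi(T_2)\subset p^j\Zp,\qquad h(T_1,T_2)\leq1 .
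\]
Let $D'\subset D_{W(\cO)}[1/p]$ be the Dieudonn\'e module of $\cG'=\cG(T_1,T_2)$ over $W(\cO)$. We have $D'\otimes W(K)=(T_1^\vee\oplus T_2)\otimes W(K)$. By \eqref{eqn:integral}, the first projection maps $D'$ into $T_1^\vee\otimes W(\cO)$.

The image of $D'/p$ in $T_1^\vee\otimes\cO$ is the quotient of $D'/p$ by the Hodge filtration. This is the Lie algebra of the dual of $\cG'$, and $F$ induces its Hasse--Witt map. Lift a basis of it to $D'$. Let $a_j\in W(\cO)$ be the determinant of the projections of these $r$ elements, in a basis of $T_1^\vee$. Then the Hasse invariant of the dual of $\cG'$ has valuation $(p-1)v(\bar a_j)$. Duality preserves this valuation \cite[Proposition~2]{Far}, so $v(\bar a_j)\leq1$. Since $\varphi\in T_1^\vee$, Cramer's rule gives an element
\[
y_j=(a_j\varphi,\,y_j')\in D'\subset D_{W(\cO)}[1/p],\qquad\text{and we have}\quad\psi(y_j')\in p^jW(K).
\]

By \eqref{eqn:integral} and Cramer's rule again, there is $b\in W(\cO)$ with $\bar b\neq0$ such that $b\psi$ maps $D^1\cap D_{W(\cO)}[1/p]$ into $W(\cO)[1/p]$. We apply this to $a_jy_0-a_0y_j$. As $W(\cO)[1/p]\cap W(K)=W(\cO)$, we get
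\[
b\,a_j\,\psi(y_0')\in W(\cO)+p^jW(K).
\]
By \eqref{eqn:inverse} we have $v_{j-1}(\psi(y_0'))\geq-j(v(\bar b)+1)$ for all $j\geq1$. Hence $\psi(y_0')\in R^\dagger$.

Choose a basis $t_1,\dots,t_r$ of $V_0$ with $\psi(t_1)=1$ and $t_2,\dots,t_r\in\ker\psi$. The vector $y=a_0^{-1}(y_0-\psi(y_0')t_1)$ lies in $D_{L^\dagger}$, and it is congruent to $\varphi$ modulo the span of $t_2,\dots,t_r$. So the linear form
\[
\lambda(x):=y\wedge t_2\wedge\dots\wedge t_r\wedge x=\varphi\wedge t_2\wedge\dots\wedge t_r\wedge x
\]
is defined over $L^\dagger$. It kills $u$, since $\varphi\in D^0$. For $\xi\in\s_1$, the value $\lambda(\xi u)$ is a fixed non-zero multiple of $\psi(\xi\varphi)$. This is non-zero for some symmetric $\xi$, because $\varphi$ and $\psi$ are non-zero. We have contradicted Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Divisorial valuations}
We return to the setting of \S\ref{subsec:setting}.
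\begin{corsub}\label{cor:div}
Assume that $A$ has big monodromy. Let $\nu$ be an extension to $\Omega$ of the valuation of a prime divisor of $X$, and let $\varphi\in V^\vee$ be non-zero on $V_\nu$. Then there is $n\geq1$ such that
\[
\nu(H(T_1,T'))\geq\nu(H)+1
\]
for all lattices $T_1$ with $\varphi(T_1)\subset\Zp$ and all $T'\subset T$ with $T/T'\cong(\Z/p^n)^{f(\nu)+1}$.
\end{corsub}
\begin{proof}
Let $C$ be a generic linear section of $X$ of dimension one, defined over an algebraically closed field $\kappa$. Its normalisation has a point above the generic point of the given divisor. Let $\kappa[[s]]$ be the completed local ring at this point. We embed $\Omega$ in $K$ over $k(X)$ so that $v$, suitably normalised, induces $\nu$.

Let $\cG$ be the quotient of the $p$-divisible group of the formal group of $A_{\kappa[[s]]}$ by its multiplicative part. By the orthogonality theorem \cite[Exp.~IX]{SGA7}, these two subgroups are the annihilators of each other under the Weil pairing. So $\cG$ is principally polarised, and $V_0=V_\nu$. The Hasse invariant of a multiplicative group is a unit, and therefore
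\[
\nu(H(T_1,T_2))=h(T_1\cap V_\nu,\,T_2\cap V_\nu).
\]

We check that $q$ is injective. The extension parameters of $A$ over $\kappa(C)^s$ form a Galois equivariant linear map $q_A$ on $\Sym^2V$. By Remark~\ref{rmk:Bertini} this representation is irreducible, so $q_A$ is injective or zero. The map $q$ is obtained from $q_A$ by restricting to $\Sym^2V_\nu$ and passing to $K^s$. The extension $K^s/\kappa(C)^s$ is separable, so an element of $\kappa(C)^s$ which becomes a $p^n$th power is already one. Thus $q$ is injective or zero. If it were zero, the connected-\'etale sequence of $\cG$ would split over $K^s$, hence over $\kappa((s))$ by uniqueness of the splitting. The projectors would extend to $\kappa[[s]]$ by \cite[Corollary~1.2]{dJ98}. Then $\cG$ would have a non-zero \'etale summand, which is impossible.

Now suppose that no $n$ works, and choose a counterexample $(T_{1,n},T_n')$ for each $n$. The cokernel of $T_\nu\to T/T_n'$ is generated by $f(\nu)$ elements. So the image of $T_\nu$ is not contained in $p(T/T_n')$. Hence there is a surjection $\psi_n:T_\nu\to\Zp$ with $\psi_n(T_n'\cap V_\nu)\subset p^n\Zp$. Let $\psi\neq0$ be a limit point of the $\psi_n$. For each $j$ there is $n$ with $\psi(T_n'\cap V_\nu)\subset p^j\Zp$. Proposition~\ref{prop:local}, applied to $\varphi|_{V_\nu}$ and $\psi$, gives $\nu(H(T_{1,n},T_n'))\geq p^j\varepsilon$. This is a contradiction for large $j$.
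\end{proof}

\section{The minimal $p$-rank in a family}\label{sec:global}

\subsection{The main theorem}
We keep the setting of \S\ref{subsec:setting}. Let $f$ be the minimum of the $p$-ranks of the fibres of $A$.

\begin{thmsub}\label{thm:min}
Assume that $A$ has big monodromy and that $H$ is big. If $f\geq1$, then $d\leq g-f$.
\end{thmsub}

We assume these hypotheses until the end of \S\ref{subsec:Hodge}. Since $H$ is big it is non-zero, so $f<g$. Fix a surjection $\varphi:T\to\Zp$, and for $m\geq0$ set
\[
T(m):=T+p^{-m}(T\cap\ker\varphi),\qquad N_m:=H(T(m),T).
\]
By Lemma~\ref{lem:Chern} we have $H=N_0\geq N_1\geq\cdots$. So the numbers $N_m^d$ decrease to a limit $\theta\geq0$. The theorem follows from the next two propositions.

\begin{propsub}\label{prop:zero}
If $d>g-f$, then $\theta=0$.
\end{propsub}

\begin{propsub}\label{prop:positive}
We have $\theta>0$.
\end{propsub}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
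We apply Lemma~\ref{lem:Chern} with $T_2=T$, to a flag from $T^0=T(m)$ to $T^g=pT(m)$ in which $T^{g-1}=T(m-1)$. For $i<g$ the nef divisor $H(T^i,T)$ lies between $N_m$ and $N_{m-1}$. By (I1), any product of $d$ of these divisors tends to $\theta$ as $m\to\infty$. Moreover $H(T^g,T)=pN_m$. Expanding, we see that every monomial involving some $x_i$ with $i<g$ tends to $0$, while $x_g^d$ tends to $(p-1)^{-d}\theta$. So $\theta=0$.
\end{proof}

\subsection{Divisors over the deepest stratum}
Let $Z$ denote the closed locus of $p$-rank $f$, in $X$ or in any model. After replacing $X$ by the normalised blow-up of a point of $Z$, we may assume that $Z$ contains a prime divisor $Z_0$ of $X$. Fix an ample divisor $\Theta$ on $X$.

\begin{lemsub}\label{lem:pieces}
There are a constant $C$, finitely many effective divisors $\Delta_a$, and effective divisors $M_m$ and $E_{m,a}$ for $m\geq0$, with the following properties.
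\begin{enumerate}
\item\label{pieces:nef} The divisors $M_m$ and $M_m+E_{m,a}$ are nef, and both are at most $CN_m$.
\item\label{pieces:pos} For each $a$ we have $\inf_mE_{m,a}\Theta^{d-1}>0$.
\item\label{pieces:disj} The supports of $E_{m,a}$ and $\Delta_a$ are disjoint.
\item\label{pieces:Hasse} We have $H\leq C\sum_a\Delta_a$.
\end{enumerate}
\end{lemsub}
\begin{proof}
We first construct divisors supported on $Z$. Let $n\geq1$, to be chosen below. Let $T_i'$ run through the sublattices of $T$ with quotient $(\Z/p^n)^{f+1}$, and put $H_i:=H(T(m),T_i')$. By Lemma~\ref{lem:mult} and \eqref{eqn:Frob} we have $N_m\leq H_i\leq p^nN_m$. Set
\[
E_m:=\min_iH_i-N_m,\qquad M_m:=N_m+\max_i\sum_{l\neq i}H_l .
\]
These divisors are effective, and $M_m+E_m=\sum_lH_l$. By (I2), $M_m$ and $M_m+E_m$ are nef. They are bounded by a multiple of $N_m$ which does not depend on $m$. If $f(\nu)>f$, then $T_\nu$ is contained in some $T_i'$. So $E_m$ is supported on $Z$, by Lemma~\ref{lem:mult}.

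Next we choose $n$. Let $S$ be the set of extensions to $\Omega$ of the valuation of $Z_0$. It is a profinite homogeneous space under $\Aut(\Omega/k(X))$, and $\nu\mapsto V_\nu$ is equivariant. For each divisor $D$ the function $\nu\mapsto\nu(D)$ is locally constant on $S$. Its mean for the invariant probability measure is the coefficient of $Z_0$ in the normalised push-forward of $D$ to $X$. So for $D\geq0$ we have
\begin{equation}\label{eqn:mean}
D\,\Theta^{d-1}\geq(Z_0\cdot\Theta^{d-1})\int_S\nu(D)\,d\nu .
\end{equation}
The set $S_n$ of those $\nu\in S$ with $\nu(E_m)\geq1$ for all $m$ is closed. By Corollary~\ref{cor:div} and the inequality $N_m\leq H$, the union of the $S_n$ contains the open set where $\varphi|_{V_\nu}\neq0$. This open set is non-empty, as $V_\nu\neq0$ and $V$ is irreducible. By Baire's theorem we may fix $n$ such that $S_n$ contains a non-empty open set $S'$.

We now cut $E_m$ into pieces. Since $f\geq1$, the annihilator $V_\nu^\perp\subset V^\vee$ is non-zero for $\nu\in S$. Open subgroups of $\Aut(\Omega/k(X))$ act irreducibly on $V^\vee$. So there are finitely many $\nu_a\in S'$ and an integer $j\geq1$ such that the groups $T^\vee\cap V_{\nu_a}^\perp$ generate a lattice containing $p^{j-1}T^\vee$. Dually, the lattices $U_a:=T_{\nu_a}+p^jT$ satisfy
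\begin{equation}\label{eqn:span}
\bigcap_aU_a\subset pT .
\end{equation}

For a lattice $U\subset T$ with $T/U\cong(\Z/p^j)^f$, set $\Delta_U:=H(T,U)-H$. Let $\nu$ be any valuation centred in $Z$. By Lemma~\ref{lem:mult}, its centre lies outside $\supp\Delta_U$ for exactly one $U$, namely $T_\nu+p^jT$. Hence, on a large model, $Z$ is the disjoint union of the open and closed subsets $Z_U:=Z\setminus\supp\Delta_U$. Put $\Delta_a:=\Delta_{U_a}$, and let $E_{m,a}$ be the part of $E_m$ supported on $Z_{U_a}$.

Property (\ref{pieces:disj}) holds by construction. On an irreducible curve contained in $Z_{U_a}$, the divisor $M_m+E_{m,a}$ has the same degree as $M_m+E_m$. On any other irreducible curve its degree is at least that of $M_m$. This proves (\ref{pieces:nef}). We have $\nu(E_{m,a})=\nu(E_m)\geq1$ on the open set of those $\nu\in S'$ with $T_\nu+p^jT=U_a$. This set contains $\nu_a$, so (\ref{pieces:pos}) follows from \eqref{eqn:mean}.

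Finally, suppose that the centre of $\nu$ lies outside the supports of all the $\Delta_a$. Then $T_\nu\subset pT$ by Lemma~\ref{lem:mult} and \eqref{eqn:span}. As $T_\nu$ is saturated, it is zero, so the centre is outside $\supp H$. Thus $\supp H\subset\bigcup\supp\Delta_a$ on a fixed model, which gives (\ref{pieces:Hasse}).
\end{proof}

\subsection{The Hodge index argument}\label{subsec:Hodge}
We will use the following elementary fact twice.
\begin{enumerate}
\item[$(*)$] Consider a real symmetric bilinear form with at most one positive eigenvalue. If $(w,w)>0$ and $(z,w)=(z,z)=0$, then $z$ lies in the kernel of the form.
\end{enumerate}
Indeed, the form is negative semi-definite on $w^\perp$, so the Cauchy--Schwarz inequality applies there.

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
With the notation of Lemma~\ref{lem:pieces}, set
\[
P_m:=N_m+M_m+\sum_a(M_m+E_{m,a}).
\]
This divisor is nef, and $N_m\leq P_m\leq C'N_m\leq C'H$ for a constant $C'$. Each $\Delta_a$ is a difference of two nef divisors. So by (I1), all intersection numbers formed from $N_m$, $M_m$, $E_{m,a}$, $\Delta_a$, $H$ and $\Theta$ are bounded. We pass to a subsequence of the $m$ along which they all converge, and we denote the limits by dropping the index $m$. The conclusions of (I1) and (I3) remain true in the limit.

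Let $c$ be the largest integer with $P^c\Theta^{d-c}>0$. We have to show that $c=d$. Lemma~\ref{lem:pieces}(\ref{pieces:nef},\,\ref{pieces:pos}) gives $c\geq1$. A multiple of $\Theta$ is linearly equivalent to a divisor $\geq C'H$. Hence $P^i\Theta^{d-i}>0$ for all $i\leq c$.

We first show by induction on $i$ that
\begin{equation}\label{eqn:positive}
E_aP^{i-1}\Theta^{d-i}>0\qquad(1\leq i\leq c).
\end{equation}
The case $i=1$ is Lemma~\ref{lem:pieces}(\ref{pieces:pos}). Let $i\geq2$, and consider the form $(x,y)=xyP^{i-2}\Theta^{d-i}$. We have $(P,P)>0$. Suppose that $(E_a,P)=0$. Since $E_{m,a}$ is effective, $E_a$ pairs non-negatively with each nef summand in the definition of $P$. So all these pairings vanish. In particular $(E_a,M)=(E_a,M+E_a)=0$, and therefore $(E_a,E_a)=0$. By $(*)$ we get $(E_a,\Theta)=0$, contrary to the induction hypothesis. This proves \eqref{eqn:positive}.

Now suppose that $c<d$, and consider the form $(x,y)=xyP^{c-1}\Theta^{d-c-1}$. The numbers $(\Theta,\Theta)$, $(P,\Theta)$ and $(E_a,\Theta)$ are positive. The nef divisors $P_m$, $M_m$ and $M_m+E_{m,a}$ are all at most $P_m$. By (I1) and the maximality of $c$, the form vanishes on the span of $P$, $M$ and $E_a$. So $(*)$ applies to
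\[
z=(P,\Theta)E_a-(E_a,\Theta)P\qquad\text{and}\qquad w=\Theta ,
\]
and it gives $(z,\Delta_a)=0$. On the other hand $(E_a,\Delta_a)=0$, by Lemma~\ref{lem:pieces}(\ref{pieces:disj}). Hence $(P,\Delta_a)=0$ for every $a$.

By Lemma~\ref{lem:pieces}(\ref{pieces:Hasse}) and (I1), it follows that $(P,H)=0$. But $H$ is big, so a multiple of $H$ is linearly equivalent to a divisor $\geq\Theta$. Thus $(P,\Theta)=0$, a contradiction.
\end{proof}
This completes the proof of Theorem~\ref{thm:min}.

\subsection{Application to subvarieties of moduli spaces}
\begin{corsub}\label{cor:strata}
Let $Y\subset\cA_g$ be an irreducible closed subvariety of dimension $d$, generically ordinary and with big monodromy. Let $Y^*$ be its closure in $\cA_g^*$. For $0\leq j\leq\min(d,g)$, the locus of $p$-rank at most $g-j$ in $Y^*$ is non-empty, of dimension at least $d-j$. For $j=g$ it is contained in $Y$.
\end{corsub}
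\begin{proof}
We may assume that $j\geq1$. Let $Y'$ be a generic linear section of $Y^*$ of dimension $j$. It is irreducible and generically ordinary, and it has big monodromy by Remark~\ref{rmk:Bertini}. Let $X$ be a normal projective variety, birational to $Y'$, which maps to a toroidal compactification of $\cA_g$. It carries a semi-abelian scheme whose Hasse divisor is big. By Theorem~\ref{thm:min}, its minimal $p$-rank is either $0$ or at most $g-j$.

So the locus in question meets a generic linear subspace of codimension $d-j$, which proves the first assertion. The last assertion holds because boundary points have positive $p$-rank.
\end{proof}

\begin{corsub}\label{cor:curves}
Let $g\geq2$, and let $Y$ be an irreducible closed subvariety of dimension $d$ of the moduli space $\cM_g$ of smooth curves with a neat prime-to-$p$ level structure. Assume that the generic Jacobian is ordinary and has big monodromy. Then the generic curve specialises to a stable curve of $p$-rank at most $\max(g-d,0)$. If $d\geq g$, this curve is of compact type.
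\end{corsub}
\begin{proof}
We may assume that $d\geq1$. Let $X$ be a normal projective variety, generically finite over the closure of $Y$, over which the family extends to a stable curve. Let $A$ be the identity component of its Picard scheme. It has big monodromy, since this property passes to open subgroups of the Galois group. The Torelli map is quasi-finite, so $H$ is big. Now apply Theorem~\ref{thm:min}.
\end{proof}

\begin{rmksub}\label{rmk:sharp}
The bounds in Corollary~\ref{cor:strata} cannot be improved. The locus of $p$-rank at most $g-j$ has codimension $j$ in $\cA_g$ \cite{Kob}. Applying this also to the boundary strata, we see that it has codimension $j$ in $\cA_g^*$. So a generic linear section of $\cA_g^*$ of dimension $d\geq1$ meets it in dimension exactly $d-j$ for $j\leq d$, and avoids it for $j>d$. Such a section has big monodromy, by \cite[V.7]{FC} and Remark~\ref{rmk:Bertini}.
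\end{rmksub}

\end{document}
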